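\documentclass[reqno,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm1}{Theorem}
\newtheorem{lemA}{Lemma}
\renewcommand{\thelemA}{\Alph{lemA}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem*}{Remark}

\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
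\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $G$ be a connected simple Lie group with finite center and real rank at least $2$. We show the following.
\begin{enumerate}
\item For every lattice $\Gamma$ in $G$, all approximate units of the Fourier algebra $A(\Gamma)$ are unbounded in the multiplier norm.
\item There is an integer $N$ such that $C_r^*(\Lambda)$ and $A(\Lambda)$ fail Grothendieck's approximation property whenever the discrete group $\Lambda$ contains a product of $N$ lattices of $G$.
\end{enumerate}
Both statements remove complete boundedness from a theorem of Haagerup, and both cover cocompact lattices. For large $n$, the second applies to every lattice in $\Sp(n,\R)$ and to some cocompact lattices in $\SL(n,\R)$. It also applies to some groups with the rapid decay property.
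\end{abstract}

\title[Cocompact lattices and the approximation property]{C$^*$-algebras of cocompact lattices without the Banach space approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $\Gamma$ be a discrete group. We write $C_r^*(\Gamma)$ and $\mf M(\Gamma)$ for the C$^*$-algebra and the von Neumann algebra generated by the left regular representation $\lambda$, and $A(\Gamma)=\mf M(\Gamma)_*$ for the Fourier algebra. The multiplier norm $\|\phi\|_{MA}$ of a function $\phi$ on $\Gamma$ is the norm of multiplication by $\phi$ on $A(\Gamma)$. It equals the norm of the map $\lambda(\gamma)\mapsto\phi(\gamma)\lambda(\gamma)$ on $C_r^*(\Gamma)$ (cf.\ \cite{DH}). The completely bounded norm of this map can be much larger. A Banach space has the \emph{approximation property} if its identity map is a limit of finite rank operators, uniformly on compact sets.

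Throughout, $G$ is a connected simple Lie group with finite center and real rank $r\ge2$. Haagerup \cite{H} proved that no approximate unit of $A(G)$ is bounded in multiplier norm. For a lattice $\Gamma$ in $G$ he obtained less: no approximate unit of $A(\Gamma)$ is bounded in the \emph{completely bounded} norm, and $C_r^*(\Gamma)$ fails the \emph{completely bounded} approximation property. He passes from operators to multipliers of $\Gamma$, and then to multipliers of $G$, and both steps use complete boundedness.

For cocompact lattices it was conceivable that the Banach space questions have the opposite answer. Rapid decay is one of the two ingredients in Haagerup's proof of the metric approximation property for free groups \cite{H79}, and cocompact lattices in $\SL(3,\R)$ have rapid decay \cite{L00}. They therefore have many multipliers that are not completely bounded. Our first result says that there are still not enough of them.

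\begin{thm1}\label{thm:1}
Let $\Gamma$ be any lattice in $G$. Then $A(\Gamma)$ has no approximate unit that is bounded in the norm $\|\ \|_{MA}$.
\end{thm1}

The proof is in Section~\ref{s:1}. At large distances, spherical analysis on $G$ turns into Fourier analysis of invariant functions on a compact Lie algebra. This scaling limit is known from probability theory (cf.\ \cite{ABJ}). We show that bounded multipliers of $\Gamma$ act on this limit, and that an estimate near the walls of the Weyl chamber forces their radial averages to converge at a polynomial rate.

Section~\ref{s:2} deals with arbitrary finite rank operators.

\begin{thm1}\label{thm:2}
There is an integer $N$, depending only on $G$, with the following property. If a discrete group $\Lambda$ contains a direct product of $N$ lattices of $G$, then the Banach spaces $C_r^*(\Lambda)$ and $A(\Lambda)$ fail the approximation property.
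\end{thm1}

It follows that for large $n$ the approximation property fails for every lattice in $\Sp(n,\R)$ and for some cocompact lattices in $\SL(n,\R)$, and that it fails for some groups with rapid decay (Corollary~\ref{c:examples}). In the proof, long words in $N-1$ of the factors provide a matrix algebra. The matrices make an operator space estimate available in the remaining factor, and that estimate allows us to pass to longer words there. The factors then take turns. We do not decide whether one can always take $N=1$. In particular, for a single cocompact lattice in $\SL(3,\R)$ we obtain only Theorem~\ref{thm:1}.

An appendix proves the operator space estimate, with the bound on the size of the matrices that we need.

We recall the work closest to ours. In 1973, Enflo \cite{E} found a Banach space without the approximation property, and in 1981 Szankowski \cite{Sz} showed that $B(\ell^2)$ is one. We use Enflo's method of comparing traces.

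In 1989, Cowling and Haagerup \cite{CH} constructed completely bounded approximate units for lattices in simple Lie groups of real rank one with finite center. So the rank condition is necessary in both theorems.

In 2011--2013, Lafforgue and de la Salle \cite{LS} and Haagerup and de Laat \cite{HL} proved that $C_r^*(\Gamma)$ fails the operator space approximation property for every lattice $\Gamma$ in $G$. Their proofs, like ours, produce a Cauchy sequence of probability measures that escapes to infinity. This scheme is due to Lafforgue \cite{L08}, see also \cite{S19}. The survey \cite{S22} discusses the relation with Grothendieck's property.

In 2026, Lai and Liu \cite{LL} determined the exponents $p$ for which $\SL(3,\R)$ and its lattices admit completely bounded approximation by Schur multipliers of the Schatten class $S^p$.

\section{Proof of Theorem~\ref{thm:1}}\label{s:1}

Fix a Cartan decomposition $G=K\exp(\overline{\fa^+})K$, where $\fa^+$ is an open Weyl chamber in $\fa$. We identify $\fa$ with its dual by the Killing form. Let $W$ be the Weyl group, $\rho$ the half sum of the positive roots with multiplicities, and $\kappa\colon G\to\overline{\fa^+}$ the Cartan projection. Then $|g|=|\kappa(g)|$ is a length function, and we put $B_t=\{g\in G: |g|\le t\}$. Biinvariant means $K$-biinvariant. We fix a smooth biinvariant probability density $\theta$ on $G$, supported in $B_1$, with $\theta(g^{-1})=\theta(g)$. The letters $C$ and $c$ denote positive constants that may change from line to line.

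\subsection*{Passing from the lattice to the Lie group}
Choose a Borel set $\Omega$ such that $G$ is the disjoint union of the sets $\Omega\gamma$, $\gamma\in\Gamma$, and such that $|\omega|\le|\omega\gamma|$ for $\omega\in\Omega$ and $\gamma\in\Gamma$. Normalize the Haar measure by $\vol(\Omega)=1$. Define $\gamma(g)\in\Gamma$ by $g\in\Omega\gamma(g)$. As in \cite[Section~2]{H}, a bounded function $\phi$ on $\Gamma$ induces the continuous function
$$\phi^G(g)=\int_\Omega\phi(\gamma(g\omega))\,d\omega ,$$
which lies in $C_0(G)$ if $\phi\in c_0(\Gamma)$. The action $g\cdot\omega=g\omega\,\gamma(g\omega)^{-1}$ of $G$ on $\Omega$ preserves the measure. Replacing $\omega$ by $y^{-1}\cdot\omega$ gives
\begin{equation}\label{e:induce}
\phi^G(xy)=\int_\Omega\phi\big(\gamma(x\omega)\gamma(y^{-1}\omega)^{-1}\big)\,d\omega .
\end{equation}
If $\phi$ is a multiplier, we do not know that $\phi^G$ is one. However, it behaves like one on smooth functions.

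\begin{lemA}\label{l:A}
Let $F^0\in C_c(G)$, $F=\theta*F^0*\theta$ and $h\in A(G)$. For every multiplier $\phi$ of $A(\Gamma)$ and all $x,y\in G$,
$$\Big|\int_G\phi^G(xgy)F(g)h(g)\,dg\Big|\le C\,\|\phi\|_{MA}\,\|\lambda(F^0)\|\,\|h\|_{A(G)}.$$
\end{lemA}

\begin{proof}
By \eqref{e:induce} and the substitution $g=\omega'\gamma\omega^{-1}$, the integral equals
$$\int_\Omega\int_\Omega\sum_{\gamma\in\Gamma}\phi\big(\gamma(x\omega')\,\gamma\,\gamma(y^{-1}\omega)^{-1}\big)F(\omega'\gamma\omega^{-1})h(\omega'\gamma\omega^{-1})\,d\omega'\,d\omega .$$
Translations preserve the norms of $MA$ and $A(G)$, and restriction from $A(G)$ to $A(\Gamma)$ is contractive. So the sum is bounded by $\|\phi\|_{MA}\|h\|_{A(G)}$ times the norm of the operator $\sum_\gamma F(\omega'\gamma\omega^{-1})\lambda(\gamma)$ on $\ell^2(\Gamma)$. Put $\theta_z(g)=\theta(gz^{-1})$. The matrix entries of this operator are
$$F(\omega'\gamma_1\gamma_2^{-1}\omega^{-1})=\langle\lambda(F^0)\theta_{\omega\gamma_2},\theta_{\omega'\gamma_1}\rangle .$$
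Let $n(g)=\#\{\gamma\in\Gamma:g\gamma\in B_2g\}$, which is a function on $G/\Gamma$. At any point of $G$, at most $n(\omega)$ of the functions $\theta_{\omega\gamma}$ are non-zero. Hence $\delta_\gamma\mapsto\theta_{\omega\gamma}$ defines a map $\ell^2(\Gamma)\to L^2(G)$ of norm at most $n(\omega)^{1/2}\|\theta\|_2$. It remains to show that $\int_{G/\Gamma}n^{1/2}<\infty$.

This is clear if $\Gamma$ is cocompact. Otherwise, by Margulis' arithmeticity theorem and reduction theory, finitely many right translates of a Siegel set map onto $G/\Gamma$ (cf.\ \cite[Chapters~5 and~19]{WM}). Cut the Siegel set into pieces by dividing its logarithmic $\Q$-split torus coordinate into unit cubes. The piece over the cube at $H$ lies in $B_se^H$ for a fixed $s$, and has volume at most $Ce^{-c|H|}$. Thus $G/\Gamma$ is covered by sets $E_j\subseteq B_sz_j\Gamma/\Gamma$ with $\sum_j\vol(E_j)^{1/2}<\infty$. For $g\in B_sz_j$ we have $n(g)\le\#\{\gamma:g\gamma\in B_{s+2}z_j\}$, so $\int_{E_j}n\le\vol(B_{s+2})$. The Cauchy--Schwarz inequality on each $E_j$ completes the proof.
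\end{proof}

\subsection*{Wave packets at large distances}
Let $\Sigma_0^+$ be the set of indivisible positive roots and $d$ its cardinality. Put
$$\pi(H)=\prod_{\beta\in\Sigma_0^+}\beta(H),\qquad \ell(H)=\min_{\alpha\text{ simple}}\alpha(H).$$
The polynomial $\pi$ is skew, that is, $\pi\circ w=\det(w)\pi$ for $w\in W$. Let $\Xi_\nu$ be the spherical function with parameter $\nu$, which is positive definite for $\nu\in\fa$. Let $\cc$ be Harish-Chandra's function. We use the following standard facts (cf.\ \cite[Chapter~IV]{He} and \cite[Chapters~4 and~6]{GV}).
\begin{enumerate}
\item[(S1)] The image of Haar measure under $\kappa$ has density $c_1e^{2\rho(H)}(1+O(e^{-\ell(H)}))$ on $\fa^+$, where $c_1>0$.
\item[(S2)] The transform $\hat F(\nu)=\int_GF\,\Xi_{-\nu}$ takes convolutions to products. It maps the smooth biinvariant functions supported in $B_R$ onto the $W$-invariant entire functions that are $O((1+|\nu|)^{-k}e^{R|\mathrm{Im}\,\nu|})$ for all $k$. One has $\|\lambda(F)\|=\sup_\fa|\hat F|$ and $F=c_2\int_\fa\hat F(\nu)\,\Xi_\nu\,|\cc(\nu)|^{-2}d\nu$, where $c_2>0$.
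\item[(S3)] On $\fa$, the function $|\cc(\nu)|^2=\cc(\nu)\cc(-\nu)$ is $W$-invariant, and $\cc(-\nu)^{-1}=\pi(\nu)b(\nu)$, where $b$ is smooth, of polynomial growth, and $b(0)\ne0$.
\item[(S4)] For $\nu\in\fa$ and $H\in\fa^+$ one has $e^{\rho(H)}|\Xi_\nu(e^H)|\le C(1+|H|)^d$. If $\nu$ is regular and $\ell(H)\ge1$, then, uniformly in $\nu$,
$$e^{\rho(H)}\Xi_\nu(e^H)=\sum_{w\in W}\cc(w\nu)e^{i\langle w\nu,H\rangle}\big(1+O(e^{-\ell(H)})\big).$$
\end{enumerate}

Let $f\in C_c^\infty(\fa)$ be skew, and let $\tilde f(\nu)=\int_\fa f(H)e^{-i\langle\nu,H\rangle}dH$. Since $\tilde f$ vanishes on the root hyperplanes, $\tilde f/\pi$ is entire. It is also $W$-invariant. Put $P(\nu)=\prod_{\beta\in\Sigma_0^+}(1+|\beta(\nu)|)$ and fix a unit vector $H_0\in\fa^+$. Then
\begin{equation}\label{e:divide}
|(\tilde f/\pi)(\nu)|\le C\max_{z\in\C,\,|z|\le2}\frac{|\tilde f(\nu+zH_0)|}{P(\nu+zH_0)},\qquad\nu\in\fa_\C .
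\end{equation}
Indeed, some circle $|z|=t$ with $1\le t\le2$ has distance at least $1/(2d+2)$ from the $d$ points $-\beta(\nu)/\beta(H_0)$. On this circle $|\pi(\nu+zH_0)|\ge cP(\nu+zH_0)$, and \eqref{e:divide} follows from the maximum principle.

\begin{lemA}\label{l:B}
There are constants $M$ and $C$ with the following property. Let $q\in C_c^\infty(\fa^+)$ be supported in $\{|H|<1/2\}$, and let $f$ be the skew function that equals $q/\pi$ on $\fa^+$. For every $R\ge2$ there is a biinvariant $Q\in C_c(G)$ such that
\begin{gather}
\Big|\int_G\phi^G(xgy)Q(g)\,dg\Big|\le C\,\|\phi\|_{MA}\,\sup_\fa|\tilde f/\pi|,\label{e:B1}\\
\Big|\int_Gv(\kappa(g))Q(g)\,dg-\int_{\fa^+}v(RH)q(H)\,dH\Big|\le CR^{-1}\|f\|_{C^M}\|v\|_\infty\label{e:B2}
\end{gather}
for all multipliers $\phi$, all $x,y\in G$ and all bounded Borel functions $v$.
\end{lemA}

\begin{proof}
Let first $f$ be any smooth skew function supported in the unit ball. By \eqref{e:divide} and (S2), there is a biinvariant function $f_R^0$ supported in $B_R$ whose transform is $(\tilde f/\pi)(R\nu)$. Put $f_R=\theta*f_R^0*\theta$. This function is supported in $B_{2R}$. By (S2) and (S3), if $M$ is large enough,
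\begin{equation}\label{e:Anorm}
\|f_R\|_{A(G)}\le c_2\int_\fa|\hat{f_R}(\nu)|\,|\cc(\nu)|^{-2}d\nu\le CR^{-r-2d}\|f\|_{C^M}.
\end{equation}
For $\ell(H)\ge1$, we insert (S4) in the inversion formula and use $W$-invariance. This gives
$$e^{\rho(H)}f_R(e^H)=c_2|W|R^{-d}\int_\fa\tilde f(R\nu)\,\hat\theta(\nu)^2b(\nu)\,e^{i\langle\nu,H\rangle}\big(1+O(e^{-\ell(H)})\big)\,d\nu .$$
The function $\hat\theta^2b$ is smooth, of polynomial growth, and non-zero at $0$. Replace it by its value at $0$ and apply Euclidean Fourier inversion. After increasing $M$ we obtain, with a constant $c_3\neq0$,
\begin{equation}\label{e:packet}
R^{r+d}e^{\rho(H)}f_R(e^H)=c_3f(H/R)+O\big((R^{-1}+e^{-\ell(H)})\|f\|_{C^M}\big).
\end{equation}
For $\ell(H)<1$ and $|H|\le2R$, the left side is $O(\|f\|_{C^M})$ by \eqref{e:Anorm} and the first part of (S4). So \eqref{e:packet} holds there too.

Now let $f$ be as in the statement. Fix a smooth skew function $h$, supported in the unit ball and equal to $\pi$ on $\{|H|\le1/2\}$, so that $fh=q$ on $\fa^+$. Put
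$$Q=c_1^{-1}c_3^{-2}R^{r+2d}f_Rh_R .$$
Then \eqref{e:B1} follows from Lemma~\ref{l:A}, from (S2), and from \eqref{e:Anorm} applied to $h$. By (S1) and \eqref{e:packet}, the image of $Q\,dg$ under $\kappa$ has density
$$R^{-r}q(H/R)+O\big(R^{-r}(R^{-1}+e^{-\ell(H)})\|f\|_{C^M}\big)$$
on $\fa^+\cap\{|H|\le2R\}$, and vanishes elsewhere. The integral of $e^{-\ell}$ over this set is $O(R^{r-1})$, which gives \eqref{e:B2}.
\end{proof}

\subsection*{An estimate near the walls}
Let $\alpha$ be a simple root and $e=\alpha/|\alpha|$. Write the points of $\fa$ as $Z+te$ with $Z\in e^\perp$, and let $\partial_\alpha=\partial/\partial t$. Choose a smooth probability density $\psi$ on $e^\perp$, with compact support in the set where $|Z|<1/2$ and the other simple roots are positive. We regard $\sigma_\alpha=\psi(Z)\,dZ$ as a probability measure on $\overline{\fa^+}$. Choose also a probability density $\zeta\in C_c^\infty(1,2)$, and put
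$$\zeta_L(t)=L\zeta(Lt),\qquad q_L(Z+te)=\psi(Z)\zeta_L'(t).$$
For large $L$, Lemma~\ref{l:B} applies to $q_L$, and the associated skew function $f^L$ satisfies $\|f^L\|_{C^M}\le CL^{M+3}$. The next lemma is where it matters that $G$ is simple of rank at least $2$.

\begin{lemA}\label{l:C}
For large $L$ one has $\sup_\fa|\tilde{f^L}/\pi|\le C/L$.
\end{lemA}

\begin{proof}
Write $\pi(Z+te)=t\,\pi_1(Z,t)$. The polynomial $\pi_1$ is even in $t$, and it is positive for $Z\in\supp\psi$ and $|t|\le t_0$, if $t_0$ is small. For $\nu=\nu'+se$ with $\nu'\in(e^\perp)_\C$, put
$$a(\nu',t)=\int\frac{\psi(Z)}{\pi_1(Z,t)}e^{-i\langle\nu',Z\rangle}dZ .$$
The Fourier transform of $q_L/\pi$ is $\int\zeta_L'(t)\,t^{-1}e^{-ist}a(\nu',t)\,dt$. The reflection $s\mapsto-s$ belongs to $W$, so only the part that is odd in $s$ survives in the alternating sum over $W$. Hence $\tilde{f^L}(\nu)=\sum_w\det(w)E(w\nu)$, where, after an integration by parts,
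$$E(\nu)=i\int\zeta_L(t)\,\frac{\partial}{\partial t}\Big[\frac{\sin st}{t}\,a(\nu',t)\Big]dt .$$
The function in brackets is smooth and even in $t$. For $|\mathrm{Im}\,\nu|\le2$ and $|t|\le t_0$, its second derivative is $O((1+|s|)^3(1+|\nu'|)^{-3})$, because $t^{-1}\sin st=s\int_0^1\cos(stx)\,dx$ and because $a$ and its $t$-derivatives decay rapidly in $\nu'$. Since $0<t<2/L$ on the support of $\zeta_L$, we get
$$|E(\nu)|\le CL^{-1}\Big(\frac{1+|s|}{1+|\nu'|}\Big)^3,\qquad|\mathrm{Im}\,\nu|\le2 .$$
If a root $\beta$ is not orthogonal to $\alpha$, then $1+|s|\le C(1+|\beta(\nu)|)(1+|\nu'|)$. The root system is irreducible of rank at least $2$, so $\Sigma_0^+$ contains three such roots: $\alpha$, a neighbour of $\alpha$ in the Dynkin diagram, and the reflection of this neighbour in $e^\perp$. Therefore $|E(\nu)|\le CL^{-1}P(\nu)$. As $P$ is $W$-invariant, $\tilde{f^L}$ obeys the same bound, and the lemma follows from \eqref{e:divide}.
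\end{proof}

\subsection*{Radial averages of a multiplier}
From now on $\|\phi\|_{MA}\le1$, so that also $\|\phi\|_\infty\le1$. All constants are independent of $\phi$. Put
$$\Psi=\theta*\phi^G*\theta,\qquad u(H)=\Psi(e^H),\qquad u_R(H)=u(RH).$$
Then $\Psi$ is biinvariant, $|u|\le1$, and $u$ is $C$-Lipschitz on $\fa$. Since $\Psi$ is an average of translates of $\phi^G$, the bound \eqref{e:B1} holds with $\Psi$ in place of $\phi^G$.

\begin{lemA}\label{l:D}
There is a set $U=\{Y\in\fa:\ell(Y)>C_0\}$, with $C_0>0$, such that for $\chi\in C_c^\infty(U)$, $R\ge2$ and $H\in\fa^+$ with $|H|\le R$,
$$\Big|\int\chi(Y)\int_K\Psi(e^{RY}ke^H)\,dk\,dY-\int\chi(Y)u(RY+H)\,dY\Big|\le C_\chi R^{-1}.$$
\end{lemA}

\begin{proof}
There are irreducible representations $\tau_1,\dots,\tau_r$ of $G$ on Euclidean spaces, with $K$ acting by isometries and $\exp\fa$ by symmetric operators, whose highest restricted weights $\varpi_j$ form a basis of $\fa$ and have one-dimensional weight spaces $\R v_j$, $\|v_j\|=1$ (cf.\ \cite[Chapter~6]{BQ}). One has $\varpi_j(\kappa(g))=\log\|\tau_j(g)\|$. If $p_j$ is the orthogonal projection onto $\R v_j$, then
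$$\|e^{-\varpi_j(Y)}\tau_j(e^Y)-p_j\|\le e^{-\ell(Y)},\qquad Y\in\fa^+ .$$
Define $\iota(g)\in\fa$ by $\varpi_j(\iota(g))=\log\|p_j\tau_j(g)\|$. Choose $C_1$ such that $\|\tau_j(g)^{\pm1}\|\le e^{C_1|g|}$, and put $C_0=2C_1+1$. For $Y\in U$ and $|g|\le R$ it follows that $\kappa(e^{RY}g)=RY+\iota(g)+O(e^{-R})$, and hence that
$$\Psi(e^{RY}g)=u(RY+\iota(g))+O(e^{-R}).$$
The function $X\mapsto\int\chi(Y)u(RY+X)\,dY$ has Lipschitz constant at most $R^{-1}\|\nabla\chi\|_1$. So it suffices to show that $\int_K|\iota(ke^H)-H|\,dk\le C$. We have
$$0\le\varpi_j\big(H-\iota(ke^H)\big)\le-\log|\langle\tau_j(k)v_j,v_j\rangle| .$$
The right side is integrable, because $\langle\tau_j(k)v_j,v_j\rangle$ is a non-zero real analytic function on the compact connected manifold $K$.
\end{proof}

\begin{lemA}\label{l:E}
Let $\sigma$ be the convolution of the $r$ measures $\sigma_\alpha$, and let $\epsilon=1/(M+4)$. If $\chi\in C_c^\infty(U)$ and $\int\chi=0$, then
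$$|\langle u_R,\chi*\sigma\rangle|\le C_\chi R^{-\epsilon},\qquad R\ge2 .$$
\end{lemA}

\begin{proof}
Let first $\chi\in C_c^\infty(U)$ be arbitrary and fix a simple root $\alpha$. Apply Lemma~\ref{l:B} to $q_L$ and to $v(H)=\int\chi(Y)\int_K\Psi(e^{RY}ke^H)\,dk\,dY$. By biinvariance, \eqref{e:B1} and Lemma~\ref{l:C},
$$\int_Gv(\kappa(g))Q(g)\,dg=\int\chi(Y)\int_G\Psi(e^{RY}g)Q(g)\,dg\,dY=O(L^{-1}).$$
Since $\|q_L\|_1\le CL$, it now follows from \eqref{e:B2} and Lemma~\ref{l:D} that
$$|\langle u_R,\chi*q_L\rangle|\le C_\chi(L^{-1}+L^{M+3}R^{-1}).$$
The function $\chi*q_L$ is an average of translates of $\partial_\alpha\chi*\sigma_\alpha$ by vectors of length at most $2/L$. So the two functions differ by at most $C_\chi/L$ in $L^1$-norm. Taking $L=R^\epsilon$ we obtain
\begin{equation}\label{e:deriv}
|\langle u_R,\partial_\alpha\chi*\sigma_\alpha\rangle|\le C_\chi R^{-\epsilon}
\end{equation}
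for large $R$, and hence for all $R\ge2$.

Suppose now that $\int\chi=0$. The set $U$ is convex and the simple roots form a basis, so $\chi=\sum_\alpha\partial_\alpha\chi_\alpha$ with $\chi_\alpha\in C_c^\infty(U)$. Since $U+\overline{\fa^+}\subseteq U$, we may apply \eqref{e:deriv} to the convolution of $\chi_\alpha$ with the measures $\sigma_\beta$, $\beta\neq\alpha$. Summing over $\alpha$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Let $D$ denote the push-forward of measures under $H\mapsto2H$. Choose a probability density $\chi_0\in C_c^\infty(U)$ and put $m=\chi_0*\sigma*D^{-1}\sigma$. Then
$$Dm-m=(D\chi_0*D\sigma-\chi_0*D^{-1}\sigma)*\sigma .$$
The function in parentheses belongs to $C_c^\infty(U)$ and has integral $0$. Also $\langle u_{2R},m\rangle=\langle u_R,Dm\rangle$. Define probability measures $\mu_k$ on $\Gamma$ by $\langle\phi,\mu_k\rangle=\langle u_{2^k},m\rangle$. Lemma~\ref{l:E} gives
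$$|\langle\phi,\mu_{k+1}-\mu_k\rangle|\le C2^{-\epsilon k}\|\phi\|_{MA}$$
for every multiplier $\phi$. If $\phi\in c_0(\Gamma)$, then $u\in C_0(\fa)$ and $\langle\phi,\mu_k\rangle\to0$. Summing from $k$ to infinity, we conclude that
\begin{equation}\label{e:rate}
|\langle\phi,\mu_k\rangle|\le C2^{-\epsilon k}\|\phi\|_{MA}\qquad\text{for all multipliers }\phi\in c_0(\Gamma).
\end{equation}
Suppose that $(\phi_i)$ is an approximate unit of $A(\Gamma)$ with $\sup_i\|\phi_i\|_{MA}<\infty$. The functions $\phi_i$ are uniformly bounded and tend to $1$ pointwise, so $\langle\phi_i,\mu_k\rangle\to1$ for each $k$. For large $k$ this contradicts \eqref{e:rate}.
\end{proof}

\begin{rem*}
By the uniform boundedness principle, Theorem~\ref{thm:1} rules out any analogue of Fej\'er's theorem. For every sequence of finitely supported functions $\phi_n$ on $\Gamma$, there is an $x\in C_r^*(\Gamma)$, with Fourier coefficients $x_\gamma$, such that $\sum_\gamma\phi_n(\gamma)x_\gamma\lambda(\gamma)$ does not converge to $x$, even weakly.
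\end{rem*}

\section{Results about Grothendieck's approximation property}\label{s:2}

Let $\|\ \|_S$ be the Schur multiplier norm on $M_d(\C)$. For a bounded function $\phi$ on a group and an integer $d\ge1$, put
$$\|\phi\|_{[d]}=\sup\big\|(\phi(x_ay_b))_{a,b=1}^d\big\|_S ,$$
where the supremum is over all group elements $x_1,\dots,x_d,y_1,\dots,y_d$. These norms increase with $d$ and are invariant under left and right translations. Lattices in $G$ are finitely generated, and $|\ |_w$ denotes a word length. The following estimate is proved in the appendix.

\begin{prop}\label{p:inv}
There is an integer $n_G$, depending only on $G$, with the following property. For every lattice $\Gamma$ in $G$ there are a constant $C$ and probability measures $\varrho_L$ on $\Gamma$, $L=2,3,\dots$, supported in $\{|\gamma|_w\le C\log L\}$, such that
$$|\langle\phi,\varrho_L*\delta_s-\varrho_L\rangle|\le C\,\frac{|s|_w}{L}\,\|\phi\|_{[L^{n_G}]},\qquad s\in\Gamma,\ \phi\in\ell^\infty(\Gamma).$$
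\end{prop}

Let $\Lambda$ be a discrete group and $\tr$ the canonical trace on $\mf M(\Lambda)$. Following \cite{H}, we associate to a bounded map $T\colon C_r^*(\Lambda)\to\mf M(\Lambda)$ the function
$$\phi_T(g)=\tr\big(\lambda(g)^*T(\lambda(g))\big).$$
The translate $g\mapsto\phi_T(agb)$ is associated to $x\mapsto\lambda(a)^*T(\lambda(a)x\lambda(b))\lambda(b)^*$, which has the same norm as $T$.

Suppose that a group contains free generators $y,z$ of a free subgroup. For $d\ge1$, let $\eta_d$ be the probability measure on it defined by
$$c_d\,\eta_d=\frac1{d^3}\sum_{a,b=1}^d\ \sum_{|k|<d}\Big(1-\frac{|k|}d\Big)^2\delta_{y^az^ky^{-b}},\qquad c_d=\frac{2d^2+1}{3d^2}\ge\frac23 .$$
It is supported on words of length at most $3d$ in $y,z$, and its atoms have mass $O(d^{-2})$. The next lemma shows that averaging over such measures makes up for the lack of complete boundedness.

\begin{lem}\label{l:matrices}
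Let $\Lambda=\Gamma_0\times\Gamma_1\times\dots\times\Gamma_n$, where each of $\Gamma_1,\dots,\Gamma_n$ contains a free group on two given generators. Let $T\colon C_r^*(\Lambda)\to\mf M(\Lambda)$ be bounded, and put
$$\psi(g)=\sum_{h_1,\dots,h_n}\phi_T(g,h_1,\dots,h_n)\,\eta_d(h_1)\cdots\eta_d(h_n),\qquad g\in\Gamma_0 .$$
Then $\|\psi\|_{[d^n]}\le6^n\|T\|$.
\end{lem}

\begin{proof}
Consider first one of the factors $\Gamma_1,\dots,\Gamma_n$. For $t\in[0,2\pi]$ put
$$p_t=\Big|\frac1d\sum_{k=1}^de^{ikt}\lambda(z^k)\Big|^2=\frac1d\sum_{|k|<d}\Big(1-\frac{|k|}d\Big)e^{ikt}\lambda(z^k).$$
Then $0\le p_t\le1$ and $\tr(p_t)=1/d$. Define a map $J_t$ from $M_d(\C)$ to the reduced C$^*$-algebra, and a map $P_t$ from the von Neumann algebra to $M_d(\C)$, by
$$J_t(e_{ab})=\lambda(y^a)p_t\lambda(y^{-b}),\qquad P_t(x)_{ab}=d\,\tr\big(J_t(e_{ab})^*x\big).$$
Both are completely positive, and $P_t$ is normal and unital. The elements $w_a=J_t(e_{aa})-1/d$ are self-adjoint, free, and of trace zero, with $\|w_a\|\le1$ and $\tr(w_a^2)\le1/d$. Voiculescu's inequality \cite{V} states that
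$$\Big\|\sum_aw_a\Big\|\le\max_a\|w_a\|+2\Big(\sum_a\tr(w_a^2)\Big)^{1/2}.$$
Hence $\|J_t\|_{cb}=\|J_t(1)\|\le4$.

Now let $t\in[0,2\pi]^n$ and $D=d^n$. Let $J_t$ and $P_t$ denote the tensor products of these maps over the $n$ factors. The map
$$T_t=(\id\otimes P_t)\,T\,(\id\otimes J_t)\colon\ C_r^*(\Gamma_0)\otimes M_D(\C)\to\mf M(\Gamma_0)\otimes M_D(\C)$$
has norm at most $4^n\|T\|$. Average the maps $x\mapsto v_1^*T_t(v_1xv_2)v_2^*$ over all unitaries $v_1,v_2\in1\otimes M_D(\C)$. The result is an $M_D(\C)$-bimodule map, so it has the form $S_t\otimes\id$. The averaging does not change the partial trace over the vector space $M_D(\C)$. Thus
$$\|S_t\otimes\id\|\le4^n\|T\|,\qquad S_t(x)=\frac1{D^2}\sum_{a,b=1}^DT_t(x\otimes e_{ab})_{ab}.$$
Insert the Fourier expansion of $p_t$ in both $J_t$ and $P_t$. Integration in $t$ removes the terms in which the two exponents of $z$ differ, and leaves
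\begin{equation}\label{e:mean}
\frac1{(2\pi)^n}\int\phi_{S_t}(g)\,dt=c_d^n\,\psi(g).
\end{equation}

Let $x_a,y_b\in\Gamma_0$ and $A\in M_D(\C)$. Consider the unitaries $V_1=\sum_a\lambda(x_a)\otimes e_{aa}$ and $V_2=\sum_b\lambda(y_b)\otimes e_{bb}$. Then
\begin{equation}\label{e:schur}
\big(\phi_{S_t}(x_ay_b)A_{ab}\big)_{a,b}=(\tr\otimes\id)\big(V_1^*\,(S_t\otimes\id)(V_1(1\otimes A)V_2)\,V_2^*\big).
\end{equation}
So $\|\phi_{S_t}\|_{[D]}\le4^n\|T\|$, and the lemma follows from \eqref{e:mean}.
\end{proof}

The next lemma is Enflo's criterion in the form that we need.

\begin{lem}\label{l:enflo}
Let $\mu_k$ be finitely supported probability measures on $\Lambda$ that tend to $0$ pointwise. Suppose that $\sum_k\epsilon_k<\infty$ and that
$$|\langle\phi_T,\mu_{k+1}-\mu_k\rangle|\le\epsilon_k\|T\|$$
for all bounded $T\colon C_r^*(\Lambda)\to\mf M(\Lambda)$. Then $C_r^*(\Lambda)$ and $A(\Lambda)$ fail the approximation property.
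\end{lem}

\begin{proof}
These maps $T$ form the dual of the projective tensor product of the Banach spaces $C_r^*(\Lambda)$ and $A(\Lambda)$. Hence the tensors $\sum_g\mu_k(g)\lambda(g)\otimes\delta_g$ converge in that space. Write the limit as $\sum_ix_i\otimes\omega_i$ with $\sum_i\|x_i\|\|\omega_i\|<\infty$. Then $\sum_i\langle x_i,\omega_i\rangle=1$. For $x\in\mf M(\Lambda)$,
$$\sum_i\langle x,\omega_i\rangle x_i=\lim_k\sum_g\mu_k(g)\tr(\lambda(g)^*x)\lambda(g)=0,$$
because all Fourier coefficients of the limit vanish. It follows that $\sum_i\langle Sx_i,\omega_i\rangle=0$ for every finite rank operator $S$ on $C_r^*(\Lambda)$, and that $\sum_i\langle x_i,S\omega_i\rangle=0$ for every finite rank operator $S$ on $A(\Lambda)$. Both expressions are continuous in $S$ for uniform convergence on compact sets, and both equal $1$ when $S$ is the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
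Put $N=2n_G+1$. The reduced C$^*$-algebra and the Fourier algebra of a subgroup are complemented in those of the whole group, and the approximation property passes to complemented subspaces. So we may assume that $\Lambda=\Gamma_1\times\dots\times\Gamma_N$, where the $\Gamma_i$ are lattices in $G$. By the Tits alternative, each $\Gamma_i$ contains a free group on two generators. On $\Gamma_i$ define
$$\mu_{k,i}=(\eta_2*\varrho_4)*(\eta_4*\varrho_{16})*\dots*(\eta_{2^k}*\varrho_{4^k}),$$
and put $\mu_k=\mu_{k,1}\otimes\dots\otimes\mu_{k,N}$. These measures are finitely supported. They tend to $0$ pointwise, since convolution does not increase the largest mass of an atom.

Let $\|T\|\le1$. We pass from $\mu_k$ to $\mu_{k+1}$ by changing one coordinate at a time. Changing the $i$-th coordinate changes the integral of $\phi_T$ by $\langle\psi,\mu_{k+1,i}-\mu_{k,i}\rangle$, where $\psi$ is the integral of $\phi_T$ over the other $N-1$ coordinates. In each of these coordinates the measure is $\mu_{k,j}$ or $\mu_{k+1,j}$, and both are averages of two-sided translates of $\eta_{2^k}$. Since $(2^k)^{N-1}=(4^k)^{n_G}$, Lemma~\ref{l:matrices} gives
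$$\|\psi\|_{[(4^k)^{n_G}]}\le6^{N-1}.$$
On the other hand, $\mu_{k+1,i}-\mu_{k,i}$ is an average of left translates of the measures $\varrho_{4^k}*\delta_s-\varrho_{4^k}$, with $s$ in the support of $\eta_{2^{k+1}}*\varrho_{4^{k+1}}$. For such $s$ we have $|s|_w\le C2^k$. By Proposition~\ref{p:inv},
$$|\langle\psi,\mu_{k+1,i}-\mu_{k,i}\rangle|\le C\,2^k\,4^{-k}.$$
Thus Lemma~\ref{l:enflo} applies with $\epsilon_k=C2^{-k}$.
\end{proof}

Let $g\mapsto\bar g$ be induced by the automorphism $\sqrt[4]2\mapsto-\sqrt[4]2$ of $\Z[\sqrt[4]2]$, and put
$$\Gamma_n=\{g\in\SL(n,\Z[\sqrt[4]2]):\bar g^{\,t}g=1\}.$$
This is an arithmetic subgroup of a special unitary group over $\Q(\sqrt2)$, which is $\SL(n,\R)$ at one real place and compact at the other. So $\Gamma_n$ is a cocompact lattice in $\SL(n,\R)$ (cf.\ \cite[Chapters~5 and~6]{WM}). We write $\Sp(n,\R)$ for the symplectic group of rank $n$.

\begin{cor}\label{c:examples}
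For all sufficiently large $n$, the spaces $C_r^*(\Lambda)$ and $A(\Lambda)$ fail the approximation property in each of the following cases.
\begin{enumerate}
\item $\Lambda$ is the cocompact lattice $\Gamma_n$ in $\SL(n,\R)$.
\item $\Lambda$ is any lattice in $\Sp(n,\R)$.
\item $\Lambda=(\Gamma_3)^n$. This group has the rapid decay property.
\end{enumerate}
\end{cor}

\begin{proof}
The group $\Gamma_n$ contains $\lfloor n/3\rfloor$ copies of $\Gamma_3$ as diagonal blocks. So (1) and (3) follow from Theorem~\ref{thm:2}. Rapid decay holds for $\Gamma_3$ by \cite{L00} and passes to finite products \cite{J}.

For (2) we use the arithmeticity theorem and the classification of forms of type $C_n$ (cf.\ \cite[Chapter~18]{WM}). Up to commensurability and an automorphism of $\Sp(n,\R)$, the group $\Lambda$ consists of the integral points of the unitary group of a hermitian form of rank $n$ over a quaternion algebra. This algebra may be split, its center is a totally real field, and the unitary group is compact at all real places but one. Diagonalize the form and group the coordinates in pairs. This gives a product of $\lfloor n/2\rfloor$ subgroups defined over that field, each with real points $\Sp(2,\R)$. By the theorem of Borel and Harish-Chandra, $\Lambda$ meets each of them in a lattice. Now apply Theorem~\ref{thm:2} with $G=\Sp(2,\R)$.
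\end{proof}

\section{Appendix: Almost invariant measures and finite Schur multipliers}

Without the bound on the size of the matrices, estimates like Proposition~\ref{p:inv} are known from \cite{LS,HL,S19}. The polynomial bound is essential in Section~\ref{s:2}, so we give a complete proof.

The Lie algebra $\mf g$ of $G$ contains a subalgebra $\mf h$ isomorphic to $\mf{sl}(3,\R)$ or $\mf{sp}(2,\R)$ (cf.\ \cite[Section~1]{H}). In the first case let $X_1,X_2,X_3$ be the matrix units $e_{12},e_{23},e_{31}$. In the second case let them be root vectors for the roots $\epsilon_1-\epsilon_2$, $2\epsilon_2$, $-2\epsilon_1$. In both cases they generate $\mf h$. Moreover, for $i<j$ one has $(\ad X_i)^3X_j=0$, and
$$\mf v_{ij}=\mathrm{span}\{(\ad X_i)^kX_j:k\ge0\}$$
is an abelian subalgebra consisting of nilpotent elements. For nilpotent $Z\in\mf g$ we have $|\exp Z|\le C\log(2+\|Z\|)$.

Let $k(t)=\max(1-|t|,0)$ and $k_L(t)=L^{-1}k(t/L)$. Let $m_{i,L}$ be the image of $k_L(t)\,dt$ under $t\mapsto\exp(tX_i)$. For $L\ge2$ put
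$$m_L=m_{1,L}*m_{2,L}*m_{3,L}.$$
This measure is supported in $B_{C\log L}$. Fix a right invariant Riemannian distance on $G$. Left translation by $x$ has Lipschitz constant at most $Ce^{C|x|}$. Let $\mathcal F_d$ be the set of $1$-Lipschitz functions $\Phi$ on $G$ with $\|\Phi\|_{[d]}\le1$. For a finite measure $q$ put
$$\|q\|_d^*=\sup\{|\langle\Phi,q\rangle|:\Phi\in\mathcal F_d\}.$$
This seminorm is invariant under right translations.

\begin{lem}\label{l:pair}
There are constants $n_0$ and $C$, depending only on $G$, with the following property. Let $L\ge2$, $1\le L'\le L$, $d\ge L^{n_0}$, $i<j$ and $|s|\le1$. Let $z=\exp(t_1X_1)\exp(t_2X_2)$ with $|t_1|,|t_2|\le L$. Then
$$\|\delta_z*m_{i,L'}*m_{j,L}*(\delta_{\exp sX_i}-\delta_e)\|_d^*\le C/\sqrt{L'}.$$
\end{lem}

\begin{proof}
Write $X=X_i$ and $\mf v=\mf v_{ij}$, and put $Y_t=\Ad(e^{tX})X_j\in\mf v$. This is a polynomial in $t$ of degree at most $2$. Let $\Phi\in\mathcal F_d$. We have $e^{tX}e^{yX_j}e^{sX}=e^{yY_t}e^{(t+s)X}$, and translating $k_{L'}$ by $s$ changes it by at most $2/L'$ in $L^1$-norm. So it suffices to estimate $\int k_{L'}(t)I(t)\,dt$, where
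$$I(t)=\int k_L(y)\big[\Phi(ze^{yY_{t-s}}e^{tX})-\Phi(ze^{yY_t}e^{tX})\big]dy .$$
All the vectors $yY_t$ and $yY_{t-s}$ that occur lie in a ball $V$ of radius $CL^3$ about $0$ in $\mf v$. For $w\in2V$ and $|t|\le L$, the elements $ze^w$ and $e^{-w}e^{tX}$ lie in a ball $B=B_{C\log L}$.

For $x,x',y,y'\in B$ we have $\dist(xy,x'y')\le\dist(x,x')+L^{C_1}\dist(y,y')$ with a constant $C_1$. By a volume comparison, $B$ has an $L^{-C_1-2}$-net with at most $L^{n_0}$ points, where $n_0$ depends only on $G$. The matrix $(\Phi(xy))$ indexed by this net has Schur multiplier norm at most $1$. So its entries are inner products of vectors in the unit ball of a Hilbert space $\mathcal H$ (cf.\ \cite[Lemma~3.1]{H}). Rounding to the net, we get Borel maps $\xi,\eta$ from $B$ to that unit ball such that
$$|\Phi(xy)-\langle\xi(x),\eta(y)\rangle|\le1/L,\qquad x,y\in B.$$

Normalize Lebesgue measure on $\mf v$ so that $V$ has measure $1$. Define elements of $L^2(\mf v,\mathcal H)$ by
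$$\xi_0(w)=\xi(ze^w)1_{2V}(w),\qquad\eta_t(w)=\eta(e^{-w}e^{tX})1_V(w).$$
Then $\|\xi_0\|_2\le C$ and $\|\eta_t\|_2\le1$. Since $\mf v$ is abelian,
$$|\Phi(ze^ve^{tX})-\langle\xi_0(\,\cdot+v),\eta_t\rangle|\le1/L,\qquad v\in V.$$
Let hats denote Euclidean Fourier transforms, and put $g_\nu(t)=\hat k(L\nu(Y_t))$ for $\nu\in\mf v^*$. By Plancherel's theorem,
$$|I(t)|\le\frac2L+\Big(\int_{\mf v^*}|g_\nu(t-s)-g_\nu(t)|^2\,\|\hat\xi_0(\nu)\|^2d\nu\Big)^{1/2}.$$
The function $\hat k(x)=(2x^{-1}\sin(x/2))^2$ takes values in $[0,1]$ and has bounded variation on $\R$. As $\nu(Y_t)$ is a polynomial of degree at most $2$, the variation of $g_\nu$ is at most twice that of $\hat k$. Hence $\int_\R|g_\nu(t-s)-g_\nu(t)|^2dt\le C$ for all $\nu$. Since $k_{L'}\le1/L'$, the Cauchy--Schwarz inequality gives $\int k_{L'}(t)|I(t)|\,dt\le C/\sqrt{L'}$.
\end{proof}

\begin{lem}\label{l:group}
Let $L\ge2$ and $d\ge L^{n_0}$. For $g$ in a compact subset of $G$,
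$$\|m_L*\delta_g-m_L\|_d^*\le CL^{-1/7},$$
where $C$ depends only on $G$ and on the compact set.
\end{lem}

\begin{proof}
Call the left side $\Delta(g)$. By right invariance of the seminorm, $\Delta(gh)\le\Delta(g)+\Delta(h)$ and $\Delta(g^{-1})=\Delta(g)$. The same is true with any other measure in place of $m_L$.

Let $|s|\le1$. Clearly $\Delta(\exp sX_3)\le2/L$, and Lemma~\ref{l:pair} gives $\Delta(\exp sX_2)\le CL^{-1/2}$. To treat $X_1$, put $m'=m_{1,L}*m_{2,L}$. By Lemma~\ref{l:pair} and subadditivity,
$$\|m'*\delta_{\exp tX_1}-m'\|_d^*\le C(1+|t|)L^{-1/2}.$$
With $L'=L^{1/3}$, it follows that $m_L$ is within $CL^{-1/6}$ of $m'*m_{1,L'}*m_{3,L}$. By Lemma~\ref{l:pair} again, right translation by $\exp sX_1$ changes the latter measure by at most $CL^{-1/6}$. So $\Delta(\exp sX_i)\le CL^{-1/6}$ for $i=1,2,3$.

The rest is Mautner's argument. Fix a non-zero element $H$ of a split Cartan subalgebra of $\mf h$, and put $a=e^H$. Since the $X_i$ generate $\mf h$, the element $a$ is a finite product of elements $\exp sX_i$. Hence $\Delta(a)\le CL^{-1/6}$. Let $\mf n^+$ and $\mf n^-$ be the sums of the eigenspaces of $\ad H$ in $\mf g$ with positive and negative eigenvalues. The Lipschitz condition gives $\Delta(g)\le L^C\dist(g,e)$. Conjugating by $a^{\mp n}$, we get
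$$\Delta(\exp Z)\le2n\Delta(a)+CL^Ce^{-cn},\qquad Z\in\mf n^\pm,\ \|Z\|\le1 .$$
For $n$ a large multiple of $\log L$, this is at most $CL^{-1/7}$. The subalgebra generated by $\mf n^+$ and $\mf n^-$ is a non-zero ideal, so it equals $\mf g$. Thus the elements $\exp Z$ above form a compact symmetric generating set of $G$. By Baire's theorem, every compact set lies in a power of this set, and subadditivity completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:inv}]
Put $n_G=7n_0$, $d=L^{n_G}$ and $m=m_{L^7}$. Let $\Omega$ and $\theta$ be as in Section~\ref{s:1}, and fix a bounded Borel set $E\subseteq\Omega$ of positive measure. Let $\varrho_L$ be the distribution of $\gamma(g\omega)$, where $g$ has distribution $\theta*m$, and $\omega$ is independent of $g$ and uniformly distributed on $E$. By the choice of $\Omega$,
$$|\gamma(g\omega)|\le2|g\omega|\le C\log L .$$
By the theorem of Lubotzky, Mozes and Raghunathan \cite{LMR}, $|\gamma|_w\le C(1+|\gamma|)$ on $\Gamma$. So $\varrho_L$ has the required support. By subadditivity, it suffices to prove the inequality when $s$ is one of the generators. Assume that $\|\phi\|_{[d]}\le1$.

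For a Borel set $E'\subseteq\Omega$, put $\phi_{E'}(g)=\int_{E'}\phi(\gamma(g\omega))\,d\omega$. As in \eqref{e:induce},
$$\phi_{E'}(xy)=\int_\Omega\phi\big(\gamma(x\omega)\gamma(y^{-1}\omega)^{-1}\big)\,1_{E'}(y^{-1}\cdot\omega)\,d\omega .$$
Hence $\|\phi_{E'}\|_{[d]}\le1$, and $\theta*\phi_{E'}\in C\mathcal F_d$ with $C$ independent of $E'$. For $x\in G$ put $\psi(x)=\int\phi(\gamma(gx))\,d(\theta*m)(g)$. By Lemma~\ref{l:group}, for $t$ in the bounded set $EsE^{-1}$,
\begin{equation}\label{e:last}
\Big|\int_{E'}\big(\psi(t\omega)-\psi(\omega)\big)\,d\omega\Big|=|\langle\theta*\phi_{E'},m*\delta_t-m\rangle|\le C/L .
\end{equation}
Since $\gamma(xs)=\gamma(x)s$, we have
\begin{align*}
\vol(E)^2\,\langle\phi,\varrho_L*\delta_s-\varrho_L\rangle&=\int_E\int_E\big(\psi(\omega's)-\psi(\omega)\big)\,d\omega'\,d\omega\\
&=\int_G\int_{E\cap t^{-1}Es}\big(\psi(t\omega)-\psi(\omega)\big)\,d\omega\,dt .
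\end{align*}
The inner integral vanishes unless $t\in EsE^{-1}$. By \eqref{e:last}, the right side is therefore $O(1/L)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABJ} J.-P. Anker, P. Bougerol and T. Jeulin, \emph{The infinite Brownian loop on a symmetric space}, Rev. Mat. Iberoamericana \textbf{18} (2002), 41--97.

\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem{DH} J. de Canni\`ere and U. Haagerup, \emph{Multipliers of the Fourier algebras of some simple Lie groups and their discrete subgroups}, Amer. J. Math. \textbf{107} (1985), 455--500.

\bibitem{CH} M. Cowling and U. Haagerup, \emph{Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one}, Invent. Math. \textbf{96} (1989), 507--549.

\bibitem{E} P. Enflo, \emph{A counterexample to the approximation problem in Banach spaces}, Acta Math. \textbf{130} (1973), 309--317.

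\bibitem{GV} R. Gangolli and V. S. Varadarajan, \emph{Harmonic analysis of spherical functions on real reductive groups}, Springer, 1988.

\bibitem{H79} U. Haagerup, \emph{An example of a non nuclear C$^*$-algebra, which has the metric approximation property}, Invent. Math. \textbf{50} (1979), 279--293.

\bibitem{H} U. Haagerup, \emph{Group C$^*$-algebras without the completely bounded approximation property}, J. Lie Theory \textbf{26} (2016), 861--887; arXiv:1603.00209.

\bibitem{HL} U. Haagerup and T. de Laat, \emph{Simple Lie groups without the Approximation Property}, Duke Math. J. \textbf{162} (2013), 925--964.

\bibitem{He} S. Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.

\bibitem{J} P. Jolissaint, \emph{Rapidly decreasing functions in reduced C$^*$-algebras of groups}, Trans. Amer. Math. Soc. \textbf{317} (1990), 167--196.

\bibitem{L00} V. Lafforgue, \emph{A proof of property (RD) for cocompact lattices of $\SL(3,\R)$ and $\SL(3,\C)$}, J. Lie Theory \textbf{10} (2000), 255--267.

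\bibitem{L08} V. Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. \textbf{143} (2008), 559--602.

\bibitem{LS} V. Lafforgue and M. de la Salle, \emph{Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. \textbf{160} (2011), 71--116.

\bibitem{LL} X. Lai and S. Liu, \emph{Sharp exponents for completely bounded Schur approximation on $\SL_3$ groups}, arXiv:2612.13184.

\bibitem{LMR} A. Lubotzky, S. Mozes and M. S. Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES \textbf{91} (2000), 5--53.

\bibitem{WM} D. W. Morris, \emph{Introduction to arithmetic groups}, Deductive Press, 2015.

\bibitem{S19} M. de la Salle, \emph{Strong property (T) for higher rank lattices}, Acta Math. \textbf{223} (2019), 151--193.

\bibitem{S22} M. de la Salle, \emph{Analysis on simple Lie groups and lattices}, arXiv:2204.12381.

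\bibitem{Sz} A. Szankowski, \emph{$B(H)$ does not have the approximation property}, Acta Math. \textbf{147} (1981), 89--108.

\bibitem{V} D. Voiculescu, \emph{A strengthened asymptotic freeness result for random matrices with applications to free entropy}, Internat. Math. Res. Notices (1998), 41--63.

\end{thebibliography}

\end{document}
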